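\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Spectral majorization in the Paley--Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the concentration operator of a set $E\subset\R$ of finite measure on the Paley--Wiener space of an interval. We prove that, for every $n$, the sum of its $n$ largest eigenvalues is at most the corresponding sum for an interval of length $|E|$. Equality holds only for intervals, and we determine the deficit up to constants. The case $n=1$ of the inequality is the Donoho--Stark conjecture, proved by Abreu and Speckbacher. It follows that intervals are extremal for every convex trace functional. In particular, they minimize the entanglement entropy of free fermions and the gap probability of the sine process.

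A family of rank-one perturbations first turns $E$ into an interval, at the price of making the functions vector-valued. An average over exterior powers then yields a doubly stochastic map between the two concentration operators.
\end{abstract}

\maketitle

\section{The spectral concentration problem in the Paley--Wiener space}

Let $\widehat f(\xi)=\int_\R f(x)e^{-2\pi ix\xi}\,dx$, and let $\Omega$ be a bounded interval of positive length. The space $PW(\Omega)$ consists of the $f\in L^2(\R)$ with $\widehat f$ supported in $\Omega$. A measurable set $E$ with $0<|E|<\infty$ defines the concentration operator $T_E$ on $PW(\Omega)$ by
\[
\langle T_Ef,f\rangle=\int_E|f(x)|^2\,dx .
\]
Its eigenvalues $\lambda_1(E)\ge\lambda_2(E)\ge\dots>0$ add up to $|\Omega||E|$. Their partial sums measure how well an orthonormal system can be concentrated on $E$:
\[
S_n(E):=\sum_{j=1}^n\lambda_j(E)
=\max\Big\{\sum_{j=1}^n\int_E|f_j|^2:\ f_1,\dots,f_n\text{ orthonormal in }PW(\Omega)\Big\}.
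\]
Sets that differ by a null set are identified throughout.

\begin{theorem}[Spectral majorization]\label{thm:main}
Let $E\subset\R$ be measurable with $0<|E|<\infty$, and let $I$ be an interval of the same measure. Then
\[
\sum_{j=1}^n\lambda_j(E)\le\sum_{j=1}^n\lambda_j(I)\qquad\text{for every }n\ge1 .
\]
If equality holds for some $n$, then $E$ is an interval.
\end{theorem}

The two traces agree, so the termwise inequality $\lambda_j(E)\le\lambda_j(I)$ fails for some $j$ whenever $E$ is not an interval.

The inequality for $n=1$ was conjectured by Donoho and Stark \cite{DS89}, who obtained it for $|\Omega||E|\le0.8$ in \cite{DS93}. Abreu and Speckbacher \cite{AS} proved it in full by moving the zeros of an extremal polynomial on the circle. Gorbachev and Tikhonov \cite{GT} extended that method to $L^p$ concentration of a single polynomial, with uniqueness. They also report that a revision of \cite{AS} treats a class of de Branges spaces. Zelent \cite{Z} proved stability for $n=1$, using the equality case as an input.

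For $n\ge2$, Nicola, Riccardi and Tilli \cite{NRT2} showed that maximizing sets exist, without identifying them. In the Fock space they had proved that disks are optimal among radial sets \cite{NRT1}; see also \cite{A} on the isoperimetric problem for Ky Fan norms. To our knowledge, Theorem~\ref{thm:main} is new for every $n\ge2$.

Control of all the partial sums solves many extremal problems at once. Recall that the sine process of intensity $|\Omega|$ is the determinantal point process defined by the projection onto $PW(\Omega)$.

\begin{corollary}\label{cor:convex}
Let $E$ and $I$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] If $\Phi$ is continuous and convex on $[0,\lambda_1(I)]$ and $\Phi(0)=0$, then
\[
\sum_j\Phi(\lambda_j(E))\le\sum_j\Phi(\lambda_j(I)),
\]
with values in $[-\infty,\infty)$. The inequality is strict if $E$ is not an interval, $\Phi$ is not linear, and the right side is finite.
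\item[(b)] Let $\mathcal N(E)$ be the number of points of the sine process in $E$. Then $\mathbb E\,g(\mathcal N(I))\le\mathbb E\,g(\mathcal N(E))$ for every convex $g:\R\to\R$.
\end{enumerate}
\end{corollary}

Thus, among sets of given measure, intervals are the only maximizers of $\tr T_E^p$ for $p>1$ and the only minimizers for $0<p<1$. They are also the only minimizers of the gap probability $\det(\Id-T_E)$ and of the entanglement entropy
\[
-\tr\big(T_E\log T_E+(\Id-T_E)\log(\Id-T_E)\big).
\]

The next theorem gives the order of the deficit. A \emph{median} of $E$ is a point with half of the measure of $E$ on each side.

\begin{theorem}[Sharp stability]\label{thm:stab}
Let $|\Omega|=1$, $L>0$ and $n\ge1$. There is $c=c(n,L)>0$ with the following property. Let $|E|=L$, let $I$ be the interval of length $L$ centered at a median of $E$, and put
\[
D=\int_{E\triangle I}\min\{1,\dist(x,\partial I)\}\,dx .
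\]
Then
\begin{equation}\label{eq:stab}
c\,D\le S_n(I)-S_n(E)\le4\pi D .
\end{equation}
Moreover, if $G_0$ is the projection onto the first $n$ eigenfunctions of $T_I$, every orthogonal projection $G$ of rank $n$ satisfies
\begin{equation}\label{eq:stab2}
c\,\big(|E\triangle I|^2+\|G-G_0\|_{\HS}^2\big)\le S_n(I)-\tr(GT_E).
\end{equation}
The exponent of $|E\triangle I|$ cannot be lowered.
\end{theorem}

The constant $c$ comes from compactness and is not explicit. Section~\ref{sec:circle} proves the majorization for polynomials on the circle, extending \cite[Theorem 2.1]{AS}. Our proofs need $\Omega$ to be an interval. We do not settle the problem in which $E$ and $\Omega$ are both arbitrary.

The argument of \cite{AS} rests on the real zeros of an extremal density $|f|^2$. A density $|f_1|^2+\dots+|f_n|^2$ need not vanish anywhere, so we compare the operators directly. When $E$ is a finite union of intervals we construct operators $W_\alpha$ on $PW(\Omega)$ such that
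\[
T_E=\sum_\alpha W_\alpha^*T_IW_\alpha,\qquad
\sum_\alpha W_\alpha^*W_\alpha=\Id,\qquad
\sum_\alpha W_\alpha W_\alpha^*=\Id .
\]
The first two identities give the case $n=1$, independently of \cite{AS}. The third gives every $n$.

\medskip
\noindent\textbf{Origins of the proof.}
The change of variables in Section~\ref{sec:model} is Boole's measure-preserving map \cite{Boole}, written as spectral averaging for rank-one perturbations \cite{Simon}. Its circle version uses Clark's unitary perturbations \cite{Clark}. Comparing an operator with a multiple of a scalar model is the idea behind the Haagerup--de la Harpe inequality \cite{HH}. The weights in Section~\ref{sec:ext} are those of the Shapley value, in Owen's integral form \cite{Owen}. The scheme of Section~\ref{sec:stab}, a local estimate with a boundary weight followed by compactness, is the one Zelent \cite{Z} used for $n=1$. Compactness of maximizing sequences is also studied in \cite{NRT2}.

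\section{A rank-one model for finite unions of intervals}\label{sec:model}

\subsection{The concentration operator}

After a modulation, a dilation and a translation, we may take
\[
\Omega=[0,1],\qquad |E|=L,\qquad I=(0,L).
\]
Write $PW=PW([0,1])$. Its reproducing kernels are the unit vectors $k_y=k(\cdot-y)$, where
\[
k(u)=\int_0^1e^{2\pi i\xi u}\,d\xi=\frac{e^{2\pi iu}-1}{2\pi iu}.
\]
Let $Q_y$ be the orthogonal projection onto $\C k_y$. For $V\in L^1(\R)$ put $T_V=\int V(y)Q_y\,dy$. Then $\langle T_Vf,f\rangle=\int V|f|^2$, and the trace norm satisfies $\|T_V\|_1\le\|V\|_{L^1}$. For $V\ge0$, let $S_n(V)$ be the sum of the $n$ largest eigenvalues of $T_V$. It is $1$-Lipschitz with respect to $\|V\|_{L^1}$. We set $S_0=0$.

Abbreviate $\lambda_j=\lambda_j(I)$, and let $(\psi_j)$ be a corresponding orthonormal basis of $PW$ consisting of eigenfunctions. By Slepian and Pollak \cite{SP}, $1>\lambda_1>\lambda_2>\cdots$. For fixed $n$, put $\gamma=\lambda_n-\lambda_{n+1}>0$, and let $G_0$ be the projection onto the span of $\psi_1,\dots,\psi_n$. We use Ky Fan's principle in the following form.

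\begin{lemma}\label{lem:fan}
If $0\le G\le\Id$ and $\tr G=n$, then
\[
\tr(GT_I)\le S_n(I)-\gamma\tr\big(G(\Id-G_0)\big).
\]
\end{lemma}

\begin{proof}
The numbers $g_j=\langle G\psi_j,\psi_j\rangle\in[0,1]$ satisfy $\sum_{j\le n}(1-g_j)=\sum_{j>n}g_j$. Hence
\[
S_n(I)-\tr(GT_I)=\sum_{j\le n}\lambda_j(1-g_j)-\sum_{j>n}\lambda_jg_j\ge\gamma\sum_{j>n}g_j.\qedhere
\]
\end{proof}

The main step towards Theorem~\ref{thm:main} is the following statement.

\begin{theorem}[Doubly stochastic comparison]\label{thm:channel}
Let $E$ be a finite union of intervals with $|E|=L$. There are finitely many bounded operators $W_\alpha$ on $PW$ such that
\[
\sum_\alpha W_\alpha^*T_IW_\alpha=T_E,\qquad
\sum_\alpha W_\alpha^*W_\alpha=\sum_\alpha W_\alpha W_\alpha^*=\Id .
\]
\end{theorem}

\subsection{Sweeping the set by eigenvalues}

Let $E=\bigcup_{j=1}^d(a_j,b_j)$ with $a_1<b_1<a_2<\dots<b_d$. The product below has a negative residue at each $a_j$ and equals $1-L/z+O(z^{-2})$ at infinity. Therefore
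\begin{equation}\label{eq:m}
\prod_{j=1}^d\frac{z-b_j}{z-a_j}=1-L\,m(z),\qquad m(z)=\sum_{j=1}^d\frac{v_j^2}{z-a_j},
\end{equation}
where $v=(v_1,\dots,v_d)$ is a unit vector with positive entries. Define
\[
A=\operatorname{diag}(a_1,\dots,a_d),\qquad \Pi=vv^*,\qquad H(s)=A+s\Pi,\qquad \varphi=1/m .
\]
Solving $(z-H(s))y=v$ gives, for every $s\in\C$, the identities of rational functions
\begin{equation}\label{eq:res}
(z-H(s))^{-1}v=\frac{\varphi(z)\,(z-A)^{-1}v}{\varphi(z)-s},\qquad
v^*(z-H(s))^{-1}v=\frac1{\varphi(z)-s}.
\end{equation}

Every $f\in PW$ is entire. We associate with it the entire $\C^d$-valued function
\begin{equation}\label{eq:F}
F_f(s)=f(H(s))v=\int_0^1\widehat f(\xi)\,\Theta_\xi(s)v\,d\xi,\qquad
\Theta_\xi(s)=e^{2\pi i\xi H(s)} .
\end{equation}

\begin{lemma}[Spectral averaging]\label{lem:avg}
For $f\in PW$,
\[
\int_\R|F_f(s)|^2\,ds=\int_\R|f(x)|^2\,dx,\qquad
\int_I|F_f(s)|^2\,ds=\int_E|f(x)|^2\,dx .
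\]
\end{lemma}

\begin{proof}
We have $m'<0$ on $\R$ away from the poles, so $m$ has one simple zero between any two consecutive $a_j$. Thus $\varphi$ is a rational function of degree $d$ with $d-1$ simple real poles, and $\varphi(z)=z+O(1)$ at infinity. On each of the $d$ intervals complementary to its poles, $\varphi'>0$ and $\varphi$ maps onto $\R$.

Let $x_1(s),\dots,x_d(s)$ be the inverse branches. For real $s$,
\[
\frac1{\varphi(z)-s}=\sum_{j=1}^d\frac{x_j'(s)}{z-x_j(s)} .
\]
By \eqref{eq:res}, the spectral measure of the Hermitian matrix $H(s)$ at $v$ is $\sum_jx_j'(s)\delta_{x_j(s)}$. Hence
\[
|F_f(s)|^2=\sum_j|f(x_j(s))|^2x_j'(s).
\]
Changing variables gives $\int_J|F_f|^2=\int_{\varphi^{-1}(J)}|f|^2$ for every interval $J$, including $J=\R$. The product in \eqref{eq:m} is negative exactly on $E$, so $E=\{m>1/L\}=\varphi^{-1}(I)$.
\end{proof}

\subsection{Each component determines the function}

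The next lemma is needed only for the equality case.

\begin{lemma}\label{lem:inj}
Let $0\ne u\in\C^d$ and $f\in PW$. If $u^*F_f(s)=0$ for all real $s$, then $f=0$.
\end{lemma}

\begin{proof}
By analyticity, $u^*F_f(s)=0$ for all complex $s$. The rational function $r(z)=\varphi(z)\,u^*(z-A)^{-1}v$ is not identically zero, because the $a_j$ are distinct and no $v_j$ vanishes. By \eqref{eq:res} and the holomorphic functional calculus, $u^*F_f(s)$ is the sum of the residues of $fr/(\varphi-s)$ in $\C$.

Fix a circle $|z|=R$ enclosing the poles of $\varphi$ and $r$. Take $\zeta\in\C$ with $|\zeta|$ large and put $s=\varphi(\zeta)$. The equation $\varphi(z)=s$ has $d-1$ roots near the poles of $\varphi$, and its remaining root is $\zeta$. Consequently
\[
\frac{f(\zeta)r(\zeta)}{\varphi'(\zeta)}
=-\frac1{2\pi i}\oint_{|z|=R}\frac{f(z)r(z)}{\varphi(z)-\varphi(\zeta)}\,dz=O(|\zeta|^{-1}).
\]
Since $\varphi'(\zeta)\to1$, the entire function $f$ has polynomial growth. It is a polynomial in $L^2(\R)$, hence zero.
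\end{proof}

\section{Exterior powers and the proof of Theorem~\ref{thm:channel}}\label{sec:ext}

The $d$ components of $F_f$ would suffice for the first two identities of Theorem~\ref{thm:channel}. To obtain $\sum W_\alpha W_\alpha^*=\Id$ as well, we wedge $F_f$ with columns of the unitary matrix $\Theta_1$.

\subsection{An algebraic identity}

Let $(e_J)_{|J|=p}$ be the standard orthonormal basis of $\Lambda^p\C^d$, indexed by subsets of $\{1,\dots,d\}$. For $0\le p\le d-1$ put
\[
w_p=\int_0^1\tau^p(1-\tau)^{d-1-p}\,d\tau .
\]
The index $\alpha$ runs over the pairs $(J,K)$ of subsets with $|K|=|J|+1$. For $x\in\C^d$ and a $d\times d$ matrix $U$, define
\[
[x,U]_\alpha=\sqrt{w_p}\,\big\langle x\wedge(\Lambda^pU)e_J,\,e_K\big\rangle,\qquad p=|J| .
\]
With $\adj$ denoting the adjugate matrix, set
\[
\Gamma(M)=\int_0^1\adj\big((1-\tau)\Id+\tau M\big)\,d\tau .
\]

\begin{lemma}\label{lem:alg}
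For $x,y\in\C^d$ and $d\times d$ matrices $U_1,U_2,M$,
\begin{gather}
\sum_\alpha[x,U_1]_\alpha\overline{[y,U_2]_\alpha}=y^*\,\Gamma(U_1U_2^*)\,x,\label{eq:alg1}\\
\Gamma(\Id)=\Id,\qquad \tr\big(\Gamma(M)(M-\Id)\big)=\det M-1.\label{eq:alg2}
\end{gather}
\end{lemma}

\begin{proof}
Let $c_x\omega=x\wedge\omega$ and $M=U_1U_2^*$. The left side of \eqref{eq:alg1} is $\sum_pw_p\tr\big(c_x(\Lambda^pM)c_y^*\big)$, with the trace taken on $\Lambda^{p+1}\C^d$. The adjoint $c_y^*$ is the contraction
\[
c_y^*(u_0\wedge\dots\wedge u_p)=\sum_{i=0}^p(-1)^i(y^*u_i)\,u_0\wedge\dots\wedge u_{i-1}\wedge u_{i+1}\wedge\dots\wedge u_p .
\]
Since $x\wedge x=0$, it follows that
\[
\Lambda^{p+1}(M+\varepsilon xy^*)=\Lambda^{p+1}M+\varepsilon\,c_x(\Lambda^pM)c_y^* .
\]
Insert $X=M+\varepsilon xy^*$ in the expansion
\[
\det\big((1-\tau)\Id+\tau X\big)=\sum_{q=0}^d\tau^q(1-\tau)^{d-q}\tr\Lambda^qX .
\]
Comparing coefficients of $\varepsilon$ and dividing by $\tau$ gives
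\[
y^*\adj\big((1-\tau)\Id+\tau M\big)x=\sum_{p=0}^{d-1}\tau^p(1-\tau)^{d-1-p}\tr\big(c_x(\Lambda^pM)c_y^*\big).
\]
Integration in $\tau$ proves \eqref{eq:alg1}.

The first part of \eqref{eq:alg2} is clear. For the second, integrate Jacobi's formula
\[
\frac d{d\tau}\det\big((1-\tau)\Id+\tau M\big)=\tr\Big(\adj\big((1-\tau)\Id+\tau M\big)(M-\Id)\Big).\qedhere
\]
\end{proof}

\subsection{Construction of the operators}

Define
\begin{equation}\label{eq:W}
(W_\alpha f)(s)=[F_f(s),\Theta_1(s)]_\alpha .
\end{equation}

\textit{Step 1: energy.} For real $s$ the matrix $\Theta_1(s)$ is unitary. Lemma~\ref{lem:alg} therefore gives $\sum_\alpha|W_\alpha f(s)|^2=|F_f(s)|^2$. By Lemma~\ref{lem:avg},
\begin{equation}\label{eq:energy}
\sum_\alpha\int_\R|W_\alpha f|^2=\int_\R|f|^2,\qquad
\sum_\alpha\int_I|W_\alpha f|^2=\int_E|f|^2 .
\end{equation}

\textit{Step 2: the band is preserved.} Let $A_q$ and $\Pi_q$ be the derivations induced by $A$ and $\Pi$ on $\Lambda^q\C^d$, so that
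\[
\Lambda^q\Theta_\xi(s)=e^{2\pi i\xi(A_q+s\Pi_q)} .
\]
The operator $A_q$ is Hermitian. The operator $\Pi_q$ is an orthogonal projection: in an orthonormal basis containing $v$, it fixes the basis wedges that contain $v$ and annihilates the others. The Hermitian part of the exponent is thus $-2\pi\xi(\operatorname{Im}s)\Pi_q$, and
\[
\|\Lambda^q\Theta_\xi(s)\|\le\max\{1,e^{-2\pi\xi\operatorname{Im}s}\}\qquad(\xi\ge0,\ s\in\C).
\]
Since $\Theta_1=\Theta_\xi\Theta_{1-\xi}$, formula \eqref{eq:F} gives
\[
F_f\wedge(\Lambda^p\Theta_1)e_J=\int_0^1\widehat f(\xi)\,(\Lambda^{p+1}\Theta_\xi)\big(v\wedge(\Lambda^p\Theta_{1-\xi})e_J\big)\,d\xi .
\]
Hence $|W_\alpha f(s)|\le\|f\|_2\max\{1,e^{-2\pi\operatorname{Im}s}\}$. So $e^{-\pi is}W_\alpha f(s)$ is entire of exponential type at most $\pi$, and it is square integrable on $\R$ by \eqref{eq:energy}. The Paley--Wiener theorem gives $W_\alpha f\in PW$.

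Now \eqref{eq:energy} says that $\sum W_\alpha^*W_\alpha=\Id$ and $\sum W_\alpha^*T_IW_\alpha=T_E$.

\textit{Step 3: the adjoint identity.} Fix real $s\ne t$ and put $M=\Theta_1(s)\Theta_1(t)^*$. Since $\tr\Pi=1$, we have $\det M=e^{2\pi i(s-t)}$. Also
\[
\frac d{d\xi}\,\Theta_\xi(s)\Theta_\xi(t)^*=2\pi i(s-t)\,\Theta_\xi(s)\Pi\Theta_\xi(t)^* .
\]
Let $(f_\nu)$ be an orthonormal basis of $PW$. Parseval's identity in $L^2(0,1)$, applied to each matrix entry, gives
\[
\sum_\nu F_{f_\nu}(s)F_{f_\nu}(t)^*=\int_0^1\Theta_\xi(s)\Pi\Theta_\xi(t)^*\,d\xi=\frac{M-\Id}{2\pi i(s-t)} .
\]
By Lemma~\ref{lem:alg},
\begin{align*}
\sum_\alpha\langle W_\alpha W_\alpha^*k_t,k_s\rangle
&=\sum_\nu\sum_\alpha W_\alpha f_\nu(s)\overline{W_\alpha f_\nu(t)}
=\sum_\nu F_{f_\nu}(t)^*\,\Gamma(M)\,F_{f_\nu}(s)\\
&=\frac{\tr\big(\Gamma(M)(M-\Id)\big)}{2\pi i(s-t)}
=\frac{e^{2\pi i(s-t)}-1}{2\pi i(s-t)}=\langle k_t,k_s\rangle .
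\end{align*}
This extends to $s=t$ by continuity. The kernels $k_t$ span a dense subspace, so $\sum W_\alpha W_\alpha^*=\Id$. Theorem~\ref{thm:channel} is proved.\qed

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:convex}}

We prove the theorem for weights, a form needed in Section~\ref{sec:stab}. Theorem~\ref{thm:main} is the case $V=\one_E$.

\begin{proposition}\label{prop:weights}
Let $0\le V\le1$, $\int V=L$ and $n\ge1$. Then $S_n(V)\le S_n(I)$, with equality only if $V$ is the indicator function of an interval.
\end{proposition}

\begin{proof}
\textit{Step 1: reduction to a finite union.} Let $f_1,\dots,f_n$ be orthonormal eigenfunctions for the $n$ largest eigenvalues of $T_V$, and put $\rho=\sum|f_j|^2$. This function is real analytic, is not identically zero, and tends to zero at infinity. Its positive level sets are therefore finite, and its zero set is null. Hence there is $\tau>0$ such that $E=\{\rho>\tau\}$ has measure $L$. Up to finitely many points, $E$ is a union of $d<\infty$ intervals with disjoint closures.

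Since $(\one_E-V)(\rho-\tau)\ge0$ and $\int(\one_E-V)=0$,
\[
S_n(V)=\int V\rho\le\int_E\rho\le S_n(E).
\]
Equality forces $V=\one_E$ almost everywhere. It remains to treat $E$.

\textit{Step 2: the inequality.} Let $G$ be an orthogonal projection of rank $n$ with $\tr(GT_E)=S_n(E)$. Put $G'=\sum W_\alpha GW_\alpha^*$. By Theorem~\ref{thm:channel},
\[
0\le G'\le\Id,\qquad \tr G'=n,\qquad \tr(G'T_I)=S_n(E).
\]
Lemma~\ref{lem:fan} applied to $G'$ yields
\begin{equation}\label{eq:deficit}
S_n(E)\le S_n(I)-\gamma\sum_\alpha\|(\Id-G_0)W_\alpha G\|_{\HS}^2 .
\end{equation}

\textit{Step 3: equality.} If $S_n(E)=S_n(I)$, then \eqref{eq:deficit} shows that every $W_\alpha$ maps $\ran G$ into $\ran G_0$. For $\alpha=(\emptyset,\{j\})$, the function $W_\alpha f$ is $d^{-1/2}$ times the $j$th component of $F_f$.

Suppose $d\ge2$, and let $X_1,X_2:\ran G\to\ran G_0$ be the restrictions of the first two of these operators. Both spaces have dimension $n$. In fixed bases, $\det(z_1X_1+z_2X_2)$ is a homogeneous polynomial of degree $n$ or is identically zero. It therefore vanishes at some $(z_1,z_2)\in\C^2\setminus\{0\}$. This gives $f\ne0$ and $u\ne0$ with $u^*F_f\equiv0$, contrary to Lemma~\ref{lem:inj}. Hence $d=1$.
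\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
(a) Put $b=\lambda_1(I)$, so that all the eigenvalues involved lie in $[0,b]$. For $0<t<b$,
\[
\sum_j\min\{\lambda_j(E),t\}=L-\max_{n\ge0}\big(S_n(E)-nt\big).
\]
By Theorem~\ref{thm:main}, this is at least the same quantity for $I$. It is strictly larger if $E$ is not an interval, because the maximum for $E$ is attained and the maximum for $I$ is positive. On $[0,b]$ we have
\[
\Phi(x)=\frac{\Phi(b)}b\,x-\int_{(0,b)}\Big(\min\{x,t\}-\frac{xt}b\Big)\,\Phi''(dt),
\]
where the integrand and the measure $\Phi''$ are nonnegative. Sum over the eigenvalues and use Tonelli's theorem.

(b) By \cite[Theorem 7]{HKPV}, $\mathcal N(E)$ is distributed as a sum of independent Bernoulli variables with parameters $\lambda_j(E)$. For finitely many parameters $p_j$, the expectation of $g$ of such a sum is Schur-concave \cite{KN}. Indeed, it is symmetric, and for fixed $p_1+p_2$ it is affine in $p_1p_2$ with slope $\mathbb E[g(Z+2)-2g(Z+1)+g(Z)]\ge0$, where $Z$ is the sum of the other variables.

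The vector $(\lambda_1(E),\dots,\lambda_r(E))$ is majorized by the vector whose partial sums are $\min\{S_j(I),S_r(E)\}$, $1\le j\le r$. As $r\to\infty$, these vectors converge in $\ell^1$ to the two spectra. This proves (b) for Lipschitz convex $g$. Every convex $g$ is an increasing limit of such functions.
\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

Fix $n$ and $L$, and put $\delta(x)=\min\{1,\dist(x,\partial I)\}$. Let $e(x)\in\{0,L\}$ be an endpoint nearest to $x$. Since $\|k_x-k_y\|\le\min\{2,2\pi|x-y|\}$,
\begin{equation}\label{eq:lip}
\|Q_x-Q_{e(x)}\|_1\le4\pi\delta(x).
\end{equation}

\subsection{Geometry of the optimal density}

Let $\rho_0(x)=\sum_{j\le n}|\psi_j(x)|^2=\tr(G_0Q_x)$.

\begin{lemma}\label{lem:level}
We have $\rho_0(0)=\rho_0(L)=:\tau_0$. There is $c_0>0$ such that $\rho_0-\tau_0\ge c_0\delta$ on $I$ and $\tau_0-\rho_0\ge c_0\delta$ outside $I$.
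\end{lemma}

\begin{proof}
For $t\in\R$ define $R_tf(x)=(f(x)-f(t))/(x-t)$. On the Fourier side,
\[
\widehat{R_tf}(\eta)=2\pi i\int_\eta^1e^{2\pi it(\xi-\eta)}\widehat f(\xi)\,d\xi,\qquad0\le\eta\le1 .
\]
So $R_t$ is bounded on $PW$ and norm continuous in $t$. It has no eigenvector, because $R_tf=zf$ means $f(x)(1-z(x-t))=f(t)$, which forces an entire $f\in L^2$ to vanish.

The conjugation $Cf(x)=e^{2\pi ix}\overline{f(x)}$ commutes with $T_I$, so it multiplies each $\psi_j$ by a unimodular constant. On the Fourier side it sends $\widehat f(\xi)$ to $\overline{\widehat f(1-\xi)}$. The kernel of $R_t$ depends only on $\xi-\eta$, so $CR_tC=R_t^*$. It follows that
\begin{equation}\label{eq:sym}
|\langle R_t\psi_j,\psi_i\rangle|=|\langle R_t\psi_i,\psi_j\rangle| .
\end{equation}

Let $\psi=\psi_j$ and $h=R_t\psi$. The eigenvalue equation says that $\int(\one_I-\lambda_j)\psi\overline f=0$ for all $f\in PW$. Taking $f=\psi'$ gives $|\psi(0)|=|\psi(L)|$. Next consider
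\[
g(x)=\frac{|\psi(x)|^2-|\psi(t)|^2}{x-t}=2\operatorname{Re}\big(\psi(x)\overline{h(x)}\big)-(x-t)|h(x)|^2 .
\]
It tends to zero at infinity. From $\psi'=h+(x-t)h'$ we get $g'=|h|^2+2\operatorname{Re}(\psi\overline{h'})$. Integrate $g'$ against $\lambda_j-\one_I$ and use the eigenvalue equation with $f=h'$. For $t\ne0,L$ this gives
\[
\frac{L\,\big(|\psi_j(t)|^2-|\psi_j(0)|^2\big)}{t(L-t)}=g(0)-g(L)=\sum_i(\lambda_j-\lambda_i)|\langle R_t\psi_j,\psi_i\rangle|^2 .
\]
Sum over $j\le n$. The terms with $i\le n$ cancel by \eqref{eq:sym}, and so
\[
\frac{L\,(\rho_0(t)-\tau_0)}{t(L-t)}\ge\gamma\,\|(\Id-G_0)R_tG_0\|_{\HS}^2 .
\]
The right side is continuous on $\R$. It never vanishes, since $R_t$ has no nonzero finite-dimensional invariant subspace. This proves the two bounds on any compact interval, and it shows that $\tau_0>0$. For large $|t|$, use $\rho_0(t)\to0$.
\end{proof}

\subsection{A local estimate}

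Translate $E$ so that the chosen median is $L/2$, and put $h=\one_E-\one_I$. Then $D=\int|h|\delta$, and $h$ has integral zero on each side of $L/2$. Hence $T_h=\int h(x)(Q_x-Q_{e(x)})\,dx$. By \eqref{eq:lip} and Lemma~\ref{lem:level},
\begin{equation}\label{eq:Th}
\|T_h\|_1\le4\pi D,\qquad \tr(G_0T_h)=\int h\,(\rho_0-\tau_0)\le-c_0D .
\end{equation}
The first bound proves the upper estimate in \eqref{eq:stab}.

Let $G$ be an orthogonal projection of rank $n$ and put $X=\|G-G_0\|_{\HS}$, so that $X^2=2\tr(G(\Id-G_0))$. Lemma~\ref{lem:fan} and \eqref{eq:Th} give
\begin{align*}
\tr(GT_E)&=\tr(GT_I)+\tr(G_0T_h)+\tr\big((G-G_0)T_h\big)\\
&\le S_n(I)-\tfrac\gamma2X^2-c_0D+4\pi DX .
\end{align*}
Maximizing over $X$, we obtain
\begin{equation}\label{eq:local}
S_n(I)-S_n(E)\ge c_0D-\frac{8\pi^2}\gamma D^2 .
\end{equation}

\subsection{Compactness of maximizing sequences}

\begin{lemma}\label{lem:compact}
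If $|E_\nu|=L$ and $S_n(E_\nu)\to S_n(I)$, then $|E_\nu\triangle I|\to0$ after translating the sets and passing to a subsequence.
\end{lemma}

\begin{proof}
For $f\in PW$,
\[
\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|f|^2\le\int_\R\big(|f|^2+2|ff'|\big)\le(1+4\pi)\|f\|_2^2 .
\]
Thus $S_n(E_\nu)\le n(1+4\pi)\sup_j|E_\nu\cap[j,j+1]|$. After translations, a subsequence of $\one_{E_\nu}$ therefore converges weak-$*$ in $L^\infty$ to some $V$ with $0\le V\le1$ and $\ell:=\int V\in(0,L]$.

Suppose that $\ell<L$. Choose $r_\nu\to\infty$ so slowly that the sets
\[
E_\nu'=E_\nu\cap[-r_\nu,r_\nu],\qquad E_\nu''=E_\nu\setminus[-2r_\nu,2r_\nu]
\]
have measures tending to $\ell$ and $L-\ell$. The operator $T_{E_\nu'\cup E_\nu''}$ has the same nonzero eigenvalues as the integral operator with kernel $k(x-y)$ on $L^2(E_\nu')\oplus L^2(E_\nu'')$. The off-diagonal blocks of the latter have norm at most $L/(\pi r_\nu)$. Hence
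\[
S_n(E_\nu)\le\max_{0\le i\le n}\big(S_i(E_\nu')+S_{n-i}(E_\nu'')\big)+o(1).
\]
By Theorem~\ref{thm:main}, there is an $i$ with
\[
S_n(I)\le S_i\big((0,\ell)\big)+S_{n-i}\big((\ell,L)\big).
\]
Let $\mathcal K$ be the operator with kernel $k(x-y)$ on $L^2(I)$. The right side equals $\tr(\widetilde G\mathcal K)$ for an orthogonal projection $\widetilde G$ of rank $n$, whose range is spanned by functions supported in $(0,\ell)$ or in $(\ell,L)$. Lemma~\ref{lem:fan} holds for $\mathcal K$ with the same proof. It shows that this range is the span of $\psi_1|_I,\dots,\psi_n|_I$. But a nonzero entire function cannot vanish on an interval. Therefore $\ell=L$.

No mass escapes to infinity, and $x\mapsto Q_x$ is bounded and continuous in trace norm. Approximating this map by step functions on compact intervals, we get $\|T_{E_\nu}-T_V\|_1\to0$. So $S_n(V)=S_n(I)$. By Proposition~\ref{prop:weights}, $V=\one_I$ after one more translation. Finally $|E_\nu\triangle I|=2(L-|E_\nu\cap I|)\to0$.
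\end{proof}

\subsection{Conclusion}

Suppose that the lower bound in \eqref{eq:stab} fails for every $c>0$. Then there are sets $E_\nu$, with median-centered intervals $I_\nu$ and corresponding quantities $D_\nu$, such that
\[
0\le S_n(I)-S_n(E_\nu)<D_\nu/\nu\le2L/\nu .
\]
By Lemma~\ref{lem:compact} we may assume $|E_\nu\triangle I|\to0$. The medians then tend to $L/2$, so $D_\nu\le|E_\nu\triangle I_\nu|\to0$. This contradicts \eqref{eq:local} and proves \eqref{eq:stab}.

For \eqref{eq:stab2}, let $\Delta=S_n(I)-\tr(GT_E)$. By \eqref{eq:stab}, $\Delta\ge cD$. Lemma~\ref{lem:fan} and \eqref{eq:Th} give
\[
\tfrac\gamma2\|G-G_0\|_{\HS}^2\le S_n(I)-\tr(GT_I)\le\Delta+4\pi D .
\]
Put $\sigma=|E\triangle I|$ and $r=\sigma/(8+8L)<1$. The set $\{\delta<r\}$ has measure at most $4r\le\sigma/2$, so $D\ge\sigma^2/(16+16L)$. These estimates prove \eqref{eq:stab2} after decreasing $c$.

Lastly, take $E=(0,L-\varepsilon)\cup(L,L+\varepsilon)$ with $\varepsilon$ small. Then $|E\triangle I|=2\varepsilon$ and $D=\varepsilon^2$. By the upper bound in \eqref{eq:stab}, the exponent of $|E\triangle I|$ is optimal.\qed

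\section{Spectral majorization for analytic polynomials on the circle}\label{sec:circle}

Let $\T$ be the unit circle with normalized arc length, and let $\mathcal A_N\subset L^2(\T)$ be the polynomials of degree at most $N$. For $E\subset\T$, define $T_E^{(N)}$ on $\mathcal A_N$ by $\langle T_E^{(N)}f,f\rangle=\int_E|f|^2$.

\begin{theorem}
Let $E\subset\T$ be measurable and let $I$ be an arc of the same measure. For $1\le n\le N+1$, the sum of the $n$ largest eigenvalues of $T_E^{(N)}$ is at most the corresponding sum for $T_I^{(N)}$.
\end{theorem}

\begin{proof}
By approximation in measure, we may assume that $E$ is a union of $d\ge1$ open arcs with disjoint closures and $0<|E|<1$.

\textit{Step 1: the model.} Let $u$ be analytic in the disk, with $\operatorname{Im}u$ equal to the Poisson integral of $\pi\one_E$. Then $e^u$ is a constant times $\prod_j(z-b_j)/(z-a_j)$, where $a_j,b_j$ are the suitably ordered endpoints of the arcs. It maps the disk into the upper half-plane, is real on $\T$, and is negative exactly on $E$. Hence
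\[
B=\frac{e^u-e^{u(0)}}{e^u-\overline{e^{u(0)}}}
\]
is a Blaschke product of degree $d$ with $B(0)=0$, and $E$ is the preimage under $B$ of an arc. Since $B$ preserves arc length, we may take this arc to be $I$.

For $\zeta\in\T$ put $\sigma_\zeta=\sum_{B(w)=\zeta}|B'(w)|^{-1}\delta_w$. Partial fractions give
\[
\int\frac{d\sigma_\zeta(w)}{1-z\overline w}=\frac1{1-\overline\zeta B(z)} .
\]
On $L^2(\sigma_1)\cong\C^d$, let $U_0$ be multiplication by $w$, let $v=1$ and $\Pi=vv^*$, and set
\[
U(\zeta)=\big(\Id+(\zeta-1)\Pi\big)U_0 .
\]
The rank-one resolvent formula gives $v^*(\Id-zU(\zeta)^*)^{-1}v=1/(1-\overline\zeta B(z))$. So $\sigma_\zeta$ is the spectral measure of the unitary matrix $U(\zeta)$ at $v$.

\textit{Step 2: the operators.} For $f\in\mathcal A_N$ define
\[
W_\alpha f(\zeta)=\big[f(U(\zeta))v,\ U(\zeta)^{N+1}\big]_\alpha .
\]
Lemma~\ref{lem:alg} gives $\sum_\alpha|W_\alpha f(\zeta)|^2=\int|f|^2\,d\sigma_\zeta$. A change of variables then gives \eqref{eq:energy}, with $\T$ in place of $\R$.

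The matrix $\Lambda^qU(\zeta)=(\Id+(\zeta-1)\Pi_q)\Lambda^qU_0$ has degree at most one in $\zeta$, and $v\wedge\Pi_q\omega=0$ for every $\omega$. Therefore, for $0\le j\le N$,
\[
U^jv\wedge(\Lambda^pU)^{N+1}e_J=(\Lambda^{p+1}U)^j\big(v\wedge(\Lambda^pU)^{N+1-j}e_J\big)
\]
has degree at most $j+(N-j)=N$. Thus $W_\alpha$ maps $\mathcal A_N$ into itself.

\textit{Step 3: the adjoint identity.} For distinct $\zeta,\eta\in\T$, put $M=U(\zeta)^{N+1}(U(\eta)^*)^{N+1}$. Since $U(\zeta)U(\eta)^*=\Id+(\zeta\overline\eta-1)\Pi$, telescoping gives
\[
\sum_{j=0}^NU(\zeta)^j\,\Pi\,(U(\eta)^*)^j=\frac{M-\Id}{\zeta\overline\eta-1},\qquad \det M=(\zeta\overline\eta)^{N+1}.
\]
Apply Lemma~\ref{lem:alg} with the orthonormal basis $1,z,\dots,z^N$. It shows that the kernel of $\sum W_\alpha W_\alpha^*$ is $((\zeta\overline\eta)^{N+1}-1)/(\zeta\overline\eta-1)$, the reproducing kernel of $\mathcal A_N$.

All three identities of Theorem~\ref{thm:channel} therefore hold on $\mathcal A_N$. The inequality follows as in Step 2 of Proposition~\ref{prop:weights}, which does not need $\gamma>0$.
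\end{proof}

\end{document}
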